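\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem*{theo}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
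\newcommand{\cU}{\mathcal{U}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vint}{\int_{[M]^{\vir}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Dol}{Dol}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dv}{div}

\title[Virasoro symmetries on Calabi--Yau fourfolds]{Virasoro symmetries of Donaldson--Thomas invariants of Calabi--Yau fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Virasoro constraints for the Oh--Thomas virtual classes of projective moduli spaces of sheaves and complexes on Calabi--Yau fourfolds. They follow from one second-order equation, which holds on every oriented projective $(-2)$-shifted symplectic derived scheme. As an application, we show that descendent invariants see only the Hodge classes in the middle cohomology.
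\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The vector fields $x^{k+1}\partial_x$ act on symmetric polynomials, and in several theories a twist of this action survives the passage to invariants. Khovanov and Rozansky found such an action on triply graded link homology \cite{KR}. Qi, Robert, Sussan and Wagner \cite{QRSW1,QRSW2} let the vector fields act on the decorations of foams, extended them by the Leibniz rule, and added correction terms built from power sums. The corrected operators commute with foam evaluation, and further flat twists make an $\mathfrak{sl}_2$-subalgebra act on equivariant $\mathfrak{gl}_N$-link homology. Since the evaluation of a decorated sphere is an integral over a Grassmannian, their result can be read as a rule for integrating characteristic classes by parts. In this paper we carry that mechanism over to a problem in enumerative geometry.

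For moduli spaces of sheaves, identities of this kind are called Virasoro constraints. Moreira, Oblomkov, Okounkov and Pandharipande conjectured them for stable pairs on threefolds and proved the stationary toric case \cite{MOOP}. Moreira found the role of the Hodge grading and treated Hilbert schemes of surfaces with $H^1=0$ \cite{Mor}, and van Bree proposed a version in higher rank \cite{vB}. Bojko, Lim and Moreira gave a general formulation and proved it by wall-crossing for torsion-free sheaves on curves and on surfaces with $h^{1,0}=h^{2,0}=0$ \cite{BLM}. See \cite{Boj,LM} for quivers and \cite{Ras} for Quot schemes of curves. All of these results concern two-term obstruction theories.

On a Calabi--Yau fourfold the obstruction theory has three terms. The virtual class, due to Cao--Leung in special cases \cite{CL} and to Borisov--Joyce \cite{BJ} and Oh--Thomas \cite{OT} in general, is a localized square root of an Euler class. Bojko, Lim and Moreira state in \cite[Section 1.2]{BLM} that Virasoro constraints are expected for this class, and leave the question open. We know of no earlier proof for a general class of moduli spaces on compact fourfolds.

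The operators that we need are $L_k=R_k+\frac12T_k$. Here $R_k$ is the vector field $x^{k+1}\partial_x$ acting on descendents, and $T_k$ is the quadratic twist of \cite{BLM}; both are recalled in Section~\ref{sec:witt}. Our results are as follows.

\begin{theo}
Let $M$ be an oriented projective moduli space on a Calabi--Yau fourfold $X$, in the sense of Definition~\ref{dfn:moduli}. For example, $M$ may parametrize stable sheaves of any rank and dimension, ideal sheaves, or stable pairs.
\begin{itemize}
\item The Virasoro constraints hold: for every descendent $f$,
\[
\vint\ \sum_{j\ge-1}\frac{(-1)^j}{(j+1)!}\,L_jR_{-1}^{\,j+1}f=0 .
\]
\item If the rank $r$ is non-zero and the universal family has fixed determinant, then for every $k\ge-1$,
\[
\vint\Big(L_kf-\tfrac1rR_{-1}\big(p_{k+1}(\pt)f\big)\Big)=0 .
\]
\item A descendent invariant vanishes if one of its insertions is a class in $H^4(X)$ orthogonal to all rational Hodge classes.
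\item On any oriented projective $(-2)$-shifted symplectic derived scheme, the virtual class is harmonic: $\vint\Delta\omega=0$ for every tautological class $\omega$, where $\Delta$ is contraction with the inverse of the symplectic form.
\end{itemize}
\end{theo}

The last statement implies the others, and most of the work goes into proving it. We show that the Casimir operator of the Atiyah class becomes the square of an odd operator after tensoring with a complex of spinors on the normal cone. Its supertrace therefore vanishes.

Several ideas are borrowed. The Atiyah class is viewed as a Lie algebra action, following Kapranov \cite{Kap} and Markarian \cite{Mar}. Spinor complexes of isotropic sections were used by Polishchuk and Vaintrob \cite{PV}. The odd operator is modeled on Kostant's cubic Dirac operator \cite{Kos} and is built by two steps of Fedosov's recursion \cite{Fed}. Pridham related quantization to virtual classes of fourfolds \cite{Pri}, and Park viewed the symplectic form as a function on the deformation to the normal cone \cite{Par}.

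An orientation is part of our hypotheses. We do not treat strictly semistable objects, reduced virtual classes, or non-compact fourfolds.

\subsection{Outline}
Section~\ref{sec:back} collects the homological tools. The Virasoro operators and the Laplacian $\Delta$ are introduced in Section~\ref{sec:witt}. Harmonicity is proved in Section~\ref{sec:harm}, and the constraints are deduced from it in Section~\ref{sec:vir}. Sections~\ref{sec:spec} and~\ref{sec:ex} contain consequences and examples.

\subsection{Conventions}
We work over $\CC$, and functors between derived categories are derived. For a smooth projective variety $Z$ we identify the algebras $H^*(Z,\Sym(\Omega_Z[1]))$ and $H^*(Z,\CC)$, in such a way that the trace of the exponential of the Atiyah class is the Chern character. Commutators and traces obey the Koszul sign rule.

In Section~\ref{sec:harm}, objects carry a degree and an independent parity, and signs are governed by the parity. Differentials are odd of degree one. Such a complex $K$ is the sum of a part $K^+$, where degree and parity agree modulo $2$, and a part $K^-$, where they do not. We put $[K]=[K^+]-[K^-]$ and $\str_K=\tr_{K^+}-\tr_{K^-}$.

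\section{Homological background}\label{sec:back}

\subsection{Atiyah classes and traces}
Let $\fM$ be a derived Deligne--Mumford stack, locally of finite presentation, with cotangent complex $\LL$. Put $\fg=\LL^\vee[-1]$. Let $Y$ be a smooth projective variety, and write $\pi$ for projections to $Y$. The Atiyah class of a perfect complex $V$ on $\fM\times Y$ has two components,
\[
\phi_V\colon V\to V\otimes\fg^\vee,\qquad \psi_V\colon V\to V\otimes\Omega_Y[1].
\]
They are natural in $V$, compatible with pullback, and satisfy the Leibniz rule on tensor products; see \cite{Mar} and \cite[Appendix A]{STV}. Moreover $\phi$ vanishes on complexes $N$ pulled back from $Y$. Hence $\phi_V$ commutes with every morphism $u\colon V\to V\otimes N$, and in particular with $\psi_V$.

\begin{lem}\label{lem:trace}
Let $Z$ be smooth and projective. For perfect complexes $V$ on $Z\times Y$ and $N$ on $Y$, and a morphism $u\colon V\to V\otimes N$, one has
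\[
\tr(\pi_*u)=\int_Z\td(Z)\,\tr(u\,e^{\phi_V})\quad\text{in } H^0(Y,N).
\]
\end{lem}

\begin{proof}
Let $\cO_\delta$ be the structure sheaf of the diagonal of $Z\times Z$, and let $\omega=K_Z[\dim Z]$. Serre duality gives a morphism $\varepsilon\colon\cO_\delta\to\cO\boxtimes\omega$, and hence a functional
\[
\mathrm{HH}(Z)=R\Gamma(\cO_\delta\otimes\cO_\delta)\to R\Gamma(Z,\omega)\to\CC .
\]
We use two facts from \cite{Cal,Mar,Ram}. Under the Hochschild--Kostant--Rosenberg isomorphism this functional is $\int_Z\td(Z)\cdot(-)$. That isomorphism is induced by the exponential of the universal Atiyah class, so the restriction to the diagonal of the evaluation map $V\boxtimes_YV^\vee\to\cO_\delta\boxtimes\cO_Y$ sends $u$ to $\tr(ue^{\phi_V})$.

By Serre duality, $\End(\pi_*V)$ is the direct image of $V\boxtimes_Y(V^\vee\otimes\omega)$. The map $\pi_*\End V\to\End(\pi_*V)$ is induced by $\varepsilon$, and the trace on $\End(\pi_*V)$ is induced by the evaluation map. These two morphisms act on different factors of $(V\boxtimes_YV^\vee)\otimes\cO_\delta$. Applying them in the opposite order gives the formula.
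\end{proof}

\subsection{Virtual classes}

\begin{conv}\label{conv}
From now on $\bM$ is a connected derived scheme, locally of finite presentation, with a closed embedding in a projective space $A$. It carries a $(-2)$-shifted symplectic form $\sigma$ \cite{PTVV} and an orientation \cite{OT}. Its truncation is $M$, with ideal $I\subset\cO_A$. We assume that $\LL$ has even rank $2v$, since the virtual class is zero otherwise. We also fix a $\mu_r$-gerbe $\fM\to\bM$, possibly with $r=1$.
\end{conv}

The complex $\TT=\LL^\vee[1]$ has amplitude $[-1,1]$, and $\sigma$ induces a non-degenerate symmetric form $q$ on it. The next lemma is a derived version of the self-dual resolutions of \cite[Section 4]{OT}.

\begin{lem}\label{lem:filt}
The pair $(\TT,q)$ has a self-dual filtration with subobject $W^\vee[-1]$, middle term $E$ and quotient $W[1]$. Here $W$ and $E$ are vector bundles on $\bM$, of ranks $w$ and $2m=2(w-v)$. One may assume that $w>\dim M$, that $m\ge2$, and that $H^1(M,I/I^2\otimes W)=0$.
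\end{lem}

\begin{proof}
For large $k$ and $w$, choose a surjection $W^\vee=\cO(-k)^{\oplus w}\to\Omega_A$. It gives a map $P=W^\vee[-1]\to\LL[-1]\cong\TT$ which is onto on $H^1$. The restriction of $q$ to $P$ is a class in $H^2(\bM,\Lambda^2W)$. Only finitely many cohomology sheaves of $\cO_\bM$ contribute to this group, so it is zero by Serre vanishing, as is $H^1(M,I/I^2\otimes W)$.

A null-homotopy of $q|_P$ lifts $P$ to the fiber $P^\perp$ of $\TT\to P^\vee$, and makes $q$ a filtered form for $P\to P^\perp\to\TT$. The complex $P^\perp$ has amplitude $[0,1]$, and $P\to P^\perp$ is onto on $H^1$. Its cone $E$ is therefore a vector bundle.
\end{proof}

On $M$ we obtain a self-dual complex $W\to E\to W^\vee$, and $E$ is an oriented orthogonal bundle. Let $C\subset E|_M$ be the preimage of the intrinsic normal cone under $E\to[E/W]$. It has pure dimension $w$. Oh and Thomas show that $C$ is isotropic, and define $[M]^{\vir}\in A_v(M)_\QQ$ by applying to $[C]$ the square root Euler class of $E$, localized by the tautological section. The result does not depend on the resolution \cite[Section 4]{OT}.

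Let $b\colon\PP(C)\to M$ be the projection and $\ell=\cO(-1)\subset b^*E$. As $w>\dim M$, the total space of $\ell$ is proper and birational over $C$. There the tautological section lies in the isotropic subbundle $\ell$, and so \cite[Section 3]{OT}, \cite{KP}
\begin{equation}\label{eq:OT}
[M]^{\vir}=b_*\big(\sqrt e(\ell^\perp/\ell)\cap[\PP(C)]\big).
\end{equation}
Here $\sqrt e$ is the Edidin--Graham class \cite{EG}. It commutes with pullback, and equals the top Chern class of a positive maximal isotropic subbundle when one exists.

A class in $H^v(\bM,\Lambda^v\LL)$ pulls back to $H^v(Z,\Omega_Z^v)$ for every smooth projective $Z\to M$. It can thus be integrated over a $v$-cycle by resolving the components. This is compatible with proper pushforward and rational equivalence, and defines its integral over $[M]^\vir$. Classes in $H^j(\bM,\Lambda^i\LL)$ with $(i,j)\ne(v,v)$ are given integral zero.

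\subsection{Affine models}
Represent $\cO_\bM$ by a sheaf $\cB$ of dg $\cO_A$-algebras that is free graded-commutative on vector bundles $\mathcal G_i$ placed in degrees $-i<0$, as in \cite{CFK}. Its de Rham algebra $\Omega_\cB^\bullet$, graded so that the de Rham differential $d$ has degree one, computes $\bigoplus_p\Sym^p(\LL[-1])$.

We need connections, and so we use an algebraic Dolbeault resolution. Let $J\subset A\times A^\vee$ be the complement of the incidence divisor. It is affine, and $J\to A$ is a bundle of affine spaces. For a quasi-coherent sheaf $F$ on $A$, the complex
\[
\Dol(F)=\big(\Gamma(J,F\otimes\Omega^\bullet_{J/A}),\bar\partial\big)
\]
computes $R\Gamma(A,F)$ by the Poincar\'e lemma. Because $J$ is open in a product, $d$ acts on $\Dol(\Omega_\cB^\bullet)$ and anticommutes with $\bar\partial$.

Let $B$ and $\Omega^p$ be the degreewise $I$-adic completions of $\Dol(\cB)$ and $\Dol(\Omega_\cB^p)$, and let $\Omega=\bigoplus\Omega^p$. We write $D$ for the sum of $\bar\partial$ and the internal differential. Completion does not change cohomology, since it is exact and the cohomology sheaves of $\Omega_\cB^p$ are killed by $I$. The form $\sigma$ is represented by a series $\sum_{p\ge2}\sigma_p$, with $\sigma_p\in\Omega^p$ of cohomological degree zero, which is killed by $D+d$.

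Embedding $Y$ in a projective space, we define in the same way $\Dol(\cO_Y)$ and the completed algebra $B_Y$ of $\bM\times Y$. Let $\fm$ be the kernel of $B_Y\to\Dol(\cO_{M\times Y})$. Over $B_Y$, the operator $d$ is understood to be $\Dol(\cO_Y)$-linear.

\begin{lem}\label{lem:model}
Perfect complexes on $\bM\times Y$ have models which are dg $B_Y$-modules, finitely generated and projective as graded modules. These compute tensor products and mapping complexes. The model of $V$ may be chosen to reduce modulo $\fm$ to $\Dol(\bar V)$, where $\bar V$ is a bounded complex of vector bundles representing $V|_{M\times Y}$, and is a single bundle if $V$ is a bundle. The module $\Omega^1$ is homotopy equivalent to the model of $\LL[-1]$.
\end{lem}

\begin{proof}
Resolve $V$ by a bounded above dg module that is semi-free on vector bundles of finite rank in each degree. Apply $\Dol$ and complete, obtaining a module $P$. Such modules compute tensor products. They compute mapping complexes when the source has one cell, and hence in general by passing to the limit over the cells. The module $\Omega^1$ is of this form.

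We have $P/\fm P=\Dol(F)$ for a bounded above complex of bundles $F$. Let $\bar V$ be a canonical truncation of $F$ which is locally free and quasi-isomorphic to $F$. The kernel of $F\to\bar V$ becomes split exact on the affine bundle. Since $\bar\partial$ raises the bounded Dolbeault degree, the kernel of $\Dol(F)\to\Dol(\bar V)$ has the form $P'\oplus DP'$ with $P'$ graded projective. Lift $P'$ to a graded projective module $\tilde P'$ mapping to $P$. The resulting chain map from the contractible module $\tilde P'\oplus D\tilde P'$ to $P$ is a graded split injection modulo $\fm$. It is then a graded split injection, because these modules are $\fm$-adically complete in each degree. Its cokernel is the required model.
\end{proof}

Filter $\Omega_A^\bullet$ by $F^p=\bigoplus_iI^{p-i}\Omega_A^i$, where $I^j=\cO_A$ for $j\le0$. Let $\cR$ be the Rees algebra $\bigoplus_{p\in\mathbb Z}t^{-p}\Dol(F^p)^\wedge$, with differential $d+\bar\partial$. It has no $t$-torsion, and
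\[
\cR/t\cR=\Dol(\Omega_A^\bullet\otimes\cO_{C_{M/A}}).
\]
The differential induced by $d$ on the right is the Chevalley--Eilenberg differential for the action of $T_A$ on the normal cone $C_{M/A}$.

\begin{lem}\label{lem:rees}
There is a homomorphism of dg algebras $\rho\colon(\Omega[t],D+td)\to\cR$. On $1$-forms and modulo $t$, it is the canonical surjection onto $\Dol(I/I^2\to\Omega_A|_M)$. For any representative of $\sigma$,
\[
\rho(\sigma_2+t\sigma_3+t^2\sigma_4)\in t^3\cR .
\]
\end{lem}

\begin{proof}
Divide $\Omega_\cB^\bullet$ by the ideal generated by the elements $g$ and $(D+d)g$, for local sections $g$ of the $\mathcal G_i$. The quotient is $\Omega_A^\bullet$, and the quotient map $\rho_1$ intertwines $D+d$ with $d$. It sends $dg$ to $-\rho_1(Dg)\in I$, and hence sends $p$-forms to $F^p$. Set $\rho=t^{-p}\rho_1$ on $\Omega^p$.

As $\sigma_p$ has degree zero, $\rho_1(\sigma_p)$ is a function in $I^p$. The sum $\sum_p\rho_1(\sigma_p)$ is thus a function on the formal neighborhood of $J|_M$ in $J$. It has zero differential and vanishes on $J|_M$, so it is zero. Therefore $\rho_1(\sigma_2+\sigma_3+\sigma_4)\in I^5$, which is the last claim.
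\end{proof}

\section{Witt action on descendents}\label{sec:witt}

\subsection{Descendents}
Let $X$ be a smooth projective fourfold. The descendent algebra $\DD^X$ is the free supercommutative algebra on symbols $p_i(\gamma)$, for $i\ge0$, which are linear in $\gamma\in H^*(X)$ and have the parity of $\gamma$. A family $\FF$ of complexes on $X$ realizes them as
\begin{equation}\label{eq:desc}
p_i(\gamma)=i!\int_X\ch_{i+4-a}(\FF)\,\gamma,\qquad\gamma\in H^{a,b}(X).
\end{equation}
In the notation of \cite{BLM} this is $i!\ch_i^{\mathrm H}(\gamma)$. Let $p_i\in\DD^X\otimes H^*(X)$ be the even element with $\int_Xp_i\gamma=p_i(\gamma)$, and let $\dagger$ act on $H^{a,b}(X)$ by $(-1)^a$.

\subsection{Flat twists}
For $k\ge-1$, define a derivation $R_k$ and an element $T_k$ by
\begin{equation}\label{eq:RT}
R_k(p_i(\gamma))=i\,p_{i+k}(\gamma),\qquad T_k=\sum_{i+j=k}\int_Xp_i\,p_j^\dagger\,\td(X),
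\end{equation}
and set $L_k=R_k+\frac12T_k$. Thus $R_k$ acts as $\sum x^{k+1}\partial_x$ acts on power sums, and $L_{-1}=R_{-1}$.

The element $T_k$ corresponds to the polynomial $(x^{k+1}-y^{k+1})/(x-y)$, which is the derivative of $\log(x-y)$ along this vector field. Hence
\[
R_kT_l-R_lT_k=(l-k)T_{k+l}.
\]
In other words, $T$ is a flat twist in the sense of \cite{QRSW2}. So is $\frac12T$, and therefore $[L_k,L_l]=(l-k)L_{k+l}$. It follows that
\[
L_{\mathrm{wt}_0}=\sum_{j\ge-1}\frac{(-1)^j}{(j+1)!}\,L_jR_{-1}^{\,j+1}
\]
takes values in the kernel of $R_{-1}$. Integrals of elements of this kernel are unchanged when $\FF$ is tensored with a line bundle from the base \cite{BLM}.

\subsection{The Laplacian}
We return to Convention~\ref{conv}. The form $\sigma$ gives a non-degenerate symmetric pairing $\langle\,,\rangle\colon\fg\otimes\fg\to\cO[-4]$. We use the same symbol for the inverse pairing on $\fg^\vee$. Put
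\[
\cH=H^*(\bM,\Sym\fg^\vee)=H^*(\fM,\Sym\fg^\vee)=\bigoplus_{i,j}H^j(\bM,\Lambda^i\LL).
\]
Its elements are regarded as polynomial functions on $\fg$, and $i$ is called the \emph{weight}. A \emph{vector field} is a class in $H^*(\bM,\Sym\fg^\vee\otimes\fg)$; it acts on $\cH$ as a derivation.

The gradient, the divergence and the Laplacian $\Delta=\dv\circ\grad$ are defined by the usual tensor formulas, and $\Delta$ lowers the weight by two. For $h$ of even degree,
\begin{equation}\label{eq:leib}
\Delta(h\omega)=h\,\Delta\omega+2\grad(h)(\omega)+\Delta(h)\,\omega .
\end{equation}
We write $e_\alpha\otimes e^\alpha$ for the inverse pairing, as if $\fg$ had dual bases. Formulas in this notation are identities between composites of evaluation, coevaluation and symmetry maps.

The Atiyah class $\phi=\phi_V$ is a linear function on $\fg$ with values in $\End V$. Letting $e_\alpha$ act on $V$ through it, we have
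\begin{equation}\label{eq:laptr}
\Delta\tr(u\phi^{j+2})=2\sum_{a+b+c=j}\tr(u\,\phi^ae_\alpha\phi^be^\alpha\phi^c).
\end{equation}

\begin{dfn}
Consider a smooth projective $Y$, a perfect complex $N$ on $Y$, a perfect complex $V$ on $\fM\times Y$ on which $\mu_r$ acts by a character, and a morphism $u\colon V\to V\otimes N$. The space $\cT\subset\cH$ of \emph{tautological classes} is spanned by the K\"unneth components of all the elements $\tr(u\phi_V^j)\in\cH\otimes H^*(Y,N)$.
\end{dfn}

Let $u_n\colon V^{\otimes n}\to V^{\otimes n}\otimes N$ be $u$ on one factor, composed with a cyclic permutation, so that
\begin{equation}\label{eq:cyc}
\tr\big(u_n\circ(f_1\otimes\dots\otimes f_n)\big)=\tr(uf_1\cdots f_n).
\end{equation}
By the Leibniz rule, $\tr(u_n\exp\phi_{V^{\otimes n}})=\tr(ue^{n\phi})$.

\begin{lem}\label{lem:taut}
The space $\cT$ is a subalgebra of $\cH$ and is stable under $\Delta$.
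\end{lem}

\begin{proof}
Using $V^{\otimes n}\boxtimes V'^{\otimes n'}$ on $\fM\times Y\times Y'$, we see that the components of $\tr(ue^{n\phi})\tr(u'e^{n'\phi'})$ are tautological for all $n,n'\ge1$. In each weight this is a polynomial in $n$ and $n'$, so its coefficients are tautological. This proves closure under products.

Next, compose $u_n$ with $e_\alpha\otimes e^\alpha$ acting on two distinct factors of $V^{\otimes n}$. By \eqref{eq:cyc}, the components of $\tr(u\,e^{n_1\phi}e_\alpha e^{n_2\phi}e^\alpha e^{n_3\phi})$ are tautological for all $n_1,n_2,n_3\ge1$. Taking coefficients again gives the terms of \eqref{eq:laptr}.
\end{proof}

\section{The virtual class, spinors and harmonicity}\label{sec:harm}

This section proves the following result.

\begin{thm}\label{thm:harm}
In the setting of Convention~\ref{conv}, one has $\vint\Delta\omega=0$ for all $\omega\in\cT$.
\end{thm}

\subsection{The spinor complex}
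The bundle $E$ need not be spin, so we use the left Clifford module $\Sigma=\Cl(E)$. It is placed in degree zero, and its parity decomposition $\Sigma^+\oplus\Sigma^-$ is given by left multiplication by the volume element, normalized to have square one. The algebra $\cU=\Cl(E)^{\mathrm{op}}$ acts on $\Sigma$ by right multiplication. It preserves parity and is regarded as purely even.

Write $\cO_C=\bigoplus_j\cO_{C,j}$, with $\cO_{C,j}$ even of degree $j$. Let $G$ be the complex of $\cU$-modules $\cO_C\otimes\Sigma$ on $M$ whose differential is Clifford multiplication by the tautological section.

\begin{lem}\label{lem:spinor}
The complex $G$ has bounded coherent cohomology. In the rational Grothendieck group of coherent $\cU$-modules on $M$,
\[
[G]=\sum_ic_i\,\nu_{i*}(P_i\otimes U_i),\qquad c_i\in\QQ .
\]
Here $\nu_i\colon Z_i\to M$ is a map from a smooth projective variety which lifts to $\fM$, the bundle $U_i$ has rank $2^m$ and satisfies $\nu_i^*\cU=\End U_i$, and $P_i\in K^0(Z_i)$. The classes $\ch(P_i)\cap[Z_i]$ vanish in dimensions greater than $v$, and
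\[
\sum_ic_i\,\nu_{i*}\big(\ch(P_i)\cap[Z_i]\big)_v=\pm[M]^\vir .
\]
\end{lem}

\begin{proof}
On $\PP(C)$ the sequence $\cdots\to\Sigma(j)\to\Sigma(j+1)\to\cdots$ is exact. Its kernels are $\Sigma_\ell(j)$, where $\Sigma_\ell\subset b^*\Sigma$ is the subbundle annihilated by $\ell$. By Serre vanishing, for large $k$ the part of $G$ in degrees $\ge k$ is a resolution of $b_*\Sigma_\ell(k)$. This gives boundedness, and the formula
\begin{equation}\label{eq:G}
[G]=\sum_{j<k}[\cO_{C,j}]\cdot(\Sigma^+-\Sigma^-)+b_*\big([\cO_{\PP(C)}]\cdot(\Sigma_\ell^+-\Sigma_\ell^-)(k)\big).
\end{equation}

By d\'evissage, the class of a coherent sheaf on a projective scheme is a rational combination of direct images of sheaves $\cO_Z$, with $Z$ smooth, projective and generically finite over a subvariety of the support. The terms of top dimension give the cycle of the sheaf. One may require each $Z$ to factor through a given proper surjection. Apply this to $\cO_{C,j}$ on $M$ and to $\cO_{\PP(C)}$ on $\PP(C)$. We arrange that $Z$ lifts to $\fM$ and that $E|_Z$ has a positive maximal isotropic subbundle $F$, containing $\ell$ in the second case. The latter is possible since $m\ge2$.

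On $Z$ we then have $\Cl(E)=\End S$ for the spinor module $S=\Cl(E)/\Cl(E)F$, and $\Sigma=S\otimes U$ with $U=S^\vee$. The bundle $S$ is filtered with graded pieces $\Lambda^iF^\vee$, and the part annihilated by $\ell$ is filtered with graded pieces $\Lambda^i(F/\ell)^\vee$. Up to a universal shift, the parity is that of $i$.

Thus, up to a universal sign, a term coming from the first sum in \eqref{eq:G} has $\ch(P)=c_m(F)+\cdots$. This lives in dimensions at most $\dim M-m<v$. A term coming from $\PP(C)$ has $\ch(P)=c_{m-1}(F/\ell)+\cdots$, which lives in dimensions at most $(w-1)-(m-1)=v$. The parts of dimension $v$ add up to \eqref{eq:OT}.
\end{proof}

\subsection{The Casimir operator is a square}

\begin{prop}\label{prop:dirac}
There are $\lambda\in\CC^\times$, $a_0\in H^0(\bM,\fg^\vee\otimes\cU)$ and $\kappa_0\in H^4(\bM,\cU)$ with the following property. Let $V$ be a perfect complex on $\bM\times Y$, let $N$ be perfect on $Y$, and let $u\colon V\to V\otimes N$. Put
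\[
\kappa_V=\lambda\langle\phi_V,\phi_V\rangle+2\lambda\langle a_0,\phi_V\rangle+\kappa_0\ \in\ H^4(\bM\times Y,\cU\otimes\End V).
\]
Then $\kappa_V$ acts on $\pi_*(G\otimes V|_{M\times Y})$ as the square of an odd endomorphism which commutes with $u$. In particular, the supertrace of $\kappa_Vu$ on this complex is zero.
\end{prop}

\begin{proof}
We use the models of Lemma~\ref{lem:model}, and omit extension of scalars from $B$ to $B_Y$ from the notation.

\smallskip
\emph{Step 1: a Fock module.}
Choose models of $W$ and $E$, and model $\TT$ by the iterated extension of Lemma~\ref{lem:filt}. Represent $q$ by a cocycle in the complex of filtered symmetric forms. On the associated graded and modulo $\fm$, it is a non-degenerate pairing of vector bundles. It is therefore strictly non-degenerate. So, as a graded $B$-module,
\[
\TT=W[1]\oplus E\oplus W^\vee[-1],
\]
where the outer summands are isotropic, dual to each other and orthogonal to $E$. The differential is the sum of the differentials of the three summands and a skew-adjoint $B$-linear map $\Phi$ which lowers the filtration. Modulo $\fm$ we get $\Dol(W\to E\to W^\vee)$. The volume element of $E$ lifts uniquely from $M$, and is $D$-closed because its square is one.

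Let $\Cl$ be the Clifford algebra of $\TT$. Its generator $c(x)$ has the degree of $x\in\TT$ and the opposite parity. It is the tensor product of $\Cl(E)$ and the Weyl algebra of $W\oplus W^\vee$. Symmetrization identifies $\Cl$ with $\bigoplus_j\Lambda^j\TT$, and the commutator identifies $\Lambda^2\TT$ with the Lie algebra of skew-adjoint endomorphisms of $\TT$.

The algebra $\Cl$ acts on $\mathbf S=\Sym(W^\vee)\otimes\Sigma$, with $W$ acting by derivations, and its commutant is $\cU$. Give $\mathbf S$ the differential induced from $W$ and $E$, plus the action of $\Phi\in\Lambda^2\TT$. Its square is the action of the element of $\Lambda^2\TT$ corresponding to $D^2=0$. Thus $\mathbf S$ is a dg module.

Let $\tau\in\Omega^1\otimes\TT$ be a cocycle representing the identity of $\LL$. Consider its image $\bar\tau$ in $\Dol\big((I/I^2\to\Omega_A|_M)\otimes\TT\big)$. The only component of $\bar\tau$ of positive Dolbeault degree is a cocycle in $\Dol^1(I/I^2\otimes W)$. By Lemma~\ref{lem:filt}, we can remove it by changing $\tau$ by a coboundary. Then $\bar\tau$ is a chain map of sheaves representing the obstruction theory. Finally, $c(\tau)^2\in\Omega^2$ represents the class of $\sigma_2$, once $q$ is suitably normalized. Changing $\sum\sigma_p$ by a $(D+d)$-coboundary, we may assume that
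\[
c(\tau)^2=\sigma_2 .
\]

\smallskip
\emph{Step 2: the recursion.}
From here on, a $p$-form of cohomological degree $i$ is given degree $i+p$ and the parity of $i$. The variable $t$ is even of degree $-1$. Put $\cE=\cU\otimes\End V$. The algebra $\mathfrak A=\Omega\otimes\Cl\otimes\cE$ acts on $\Omega\otimes\mathbf S\otimes V$. On this module the operator
\[
Q=D+c(\tau)
\]
is odd of degree one, and $Q^2=\sigma_2$. Hence $[Q,-]$ is a differential on $\mathfrak A$.

Let $\mathfrak A_s$ be the sum of the $\Omega^p\otimes\Lambda^j\TT\otimes\cE$ with $p+j=s$. The commutator with $c(\tau)$ is the Koszul differential of the map $\TT\to\Omega^1$ given by pairing with $2\tau$. So $(\mathfrak A_s,[Q,-])$ is the tensor product of $\cE$ with the $s$-th symmetric power of the cone of this map. Since $\sigma$ is non-degenerate, the map is a homotopy equivalence. We conclude that
\begin{equation}\label{eq:acyclic}
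\mathfrak A_s\text{ is contractible for }s>0,\qquad \mathfrak A_0=\cE .
\end{equation}

Choose connections relative to $d$ on the graded projective modules $W$, $E$ and $V$, orthogonal in the case of $E$. They give an odd operator $\nabla$ of degree two on $\Omega\otimes\mathbf S\otimes V$. The operators $[D,\nabla]$ and $\nabla^2$ are $\Omega$-linear, and their commutators with the $c(x)$ are given by skew-adjoint endomorphisms of $\TT$. As the commutant of $\Cl$ is $\cE$, it follows that
\[
[D,\nabla]\in\Omega^1\otimes(\Lambda^2\TT\oplus\cE),\qquad\nabla^2\in\Omega^2\otimes(\Lambda^2\TT\oplus\cE).
\]
Also $[c(\tau),\nabla]\in\Omega^2\otimes\Lambda^1\TT$. Therefore
\[
[Q,\nabla]-\sigma_3=a+a',\qquad a\in\Omega^1\otimes\cE\subset\mathfrak A_1,\quad a'\in\mathfrak A_3 .
\]
The term $a'$ lies in $\Omega\otimes\Cl$ and does not depend on $V$. Since $[D,\nabla]$ on $V$ represents its Atiyah class, we have $a=a_0+\phi_V$ up to a universal sign, where $a_0\in\Omega^1\otimes\cU$ does not depend on $V$.

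Now $[Q,[Q,\nabla]]=[\sigma_2,\nabla]=-d\sigma_2=D\sigma_3$, so $a$ and $a'$ are cocycles. By \eqref{eq:acyclic} there are odd elements $x\in\mathfrak A_1$ and $x'\in\mathfrak A_3$ of degree two with $[Q,x]=-a$ and $[Q,x']=-a'$. We take $x'$ in $\Omega\otimes\Cl$, independent of $V$. The operator $\nabla'=\nabla+x+x'$ satisfies
\[
[Q,\nabla']=\sigma_3 .
\]

Similarly $[Q,\nabla'^2]=[\sigma_3,\nabla']=-d\sigma_3=D\sigma_4$, so $\nabla'^2-\sigma_4\in\mathfrak A$ is a cocycle. Let $\kappa$ be its component in $\mathfrak A_0$. By \eqref{eq:acyclic}, we can write $\nabla'^2-\sigma_4=\kappa-[Q,y]$ with $y$ odd of degree three. The operator $\mathbf D=Q+t\nabla'+t^2y$ obeys the Leibniz rule over $(\Omega[t],D+td)$, and
\begin{equation}\label{eq:square}
\mathbf D^2\equiv(\sigma_2+t\sigma_3+t^2\sigma_4)+t^2\kappa\pmod{t^3}.
\end{equation}

To compute $\kappa$, note that only the parts $x_0\in\Lambda^1\TT\otimes\cE$ and $x_0'\in\Lambda^3\TT$ of form degree zero contribute to it. The product of $x_0$ and $x'_0$ has no scalar component. So $\kappa$ is the sum of the scalar components of $x_0^2$ and $(x_0')^2$, and the second does not depend on $V$. The equation $[Q,x]=-a$ says that $x_0$ is $D$-closed and is mapped to the class of $-a$ by the equivalence $\TT\to\Omega^1$. The scalar component of $x_0^2$ is therefore cohomologous to $\lambda\langle a,a\rangle$, for a universal $\lambda\ne0$. Expanding $\langle a,a\rangle$ shows that the class of $\kappa$ has the stated form $\kappa_V$.

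Lastly, represent $u$ by a chain map. Statement \eqref{eq:acyclic} remains true with $\cU\otimes\Hom(V,V\otimes N)$ in place of $\cE$. The commutator $[\nabla',u]=[\nabla+x,u]$ is a cocycle in the summand $s=1$, so it equals $-[Q,u']$ for some $u'$. Hence
\begin{equation}\label{eq:u}
[\mathbf D,u+tu']\equiv0\pmod{t^2}.
\end{equation}

\smallskip
\emph{Step 3: specialization to the cone.}
Extend scalars along the map $\rho$ of Lemma~\ref{lem:rees}. We obtain a module $\widetilde K=\cR\otimes\mathbf S\otimes V$ without $t$-torsion. By that lemma and \eqref{eq:square},
\begin{equation}\label{eq:square2}
\mathbf D^2\equiv t^2\kappa\pmod{t^3}\quad\text{on }\widetilde K .
\end{equation}
The complex $K=\widetilde K/t\widetilde K$ is $\Dol(G_0\otimes\bar V)$, where
\[
G_0=\Omega_A^\bullet\otimes\cO_{C_{M/A}}\otimes\Sym(W^\vee)\otimes\Sigma=\Omega_A^\bullet\otimes\cO_{C_{M/A}\times_MW}\otimes\Sigma .
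\]
The chain map $\bar\tau$ consists of maps $T_A|_M\to W$ and $C_{M/A}\to E$. By \cite{BF}, the resulting map $C_{M/A}\times_MW\to E$ is a $T_A$-torsor over $C$.

The differential of $G_0$ has four terms. The one coming from $\cR/t\cR$ and the one coming from $T_A\to W$ add up to the relative de Rham differential of this torsor. The one coming from $C_{M/A}\to E$ and the one coming from $\Phi$ add up to Clifford multiplication by the pullback of the tautological section on $C$. By the Poincar\'e lemma, the $\cU$-linear inclusion $G\to G_0$ is a quasi-isomorphism. Thus $K$, viewed as a complex of quasi-coherent sheaves on $Y$, represents the perfect complex $\pi_*(G\otimes V|_{M\times Y})$, and $\kappa$ and $u$ act on it through their restrictions to $M\times Y$.

\smallskip
\emph{Step 4: the odd endomorphism.}
As a graded $\Dol(\cO_Y)$-module, $K$ is projective. A section of $\widetilde K\to K$ identifies $\widetilde K/t^3\widetilde K$ with $K\oplus tK\oplus t^2K$. Write $\mathbf D=d_0+td_1+t^2d_2$ accordingly. Here $d_0$ is the differential of $K$, and $d_1$, $d_2$ are odd and $\Dol(\cO_Y)$-linear. Equation \eqref{eq:square2} gives
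\[
[d_0,d_1]=0,\qquad d_1^2+[d_0,d_2]=\kappa ,
\]
and \eqref{eq:u} shows that $[d_1,u]$ is null-homotopic. So $d_1$ is the required endomorphism. As it is odd,
\[
\str(d_1^2u)=-\str(d_1ud_1)=-\str(d_1^2u),
\]
and the supertrace vanishes.
\end{proof}

\subsection{The leading term}

\begin{proof}[Proof of Theorem~\ref{thm:harm}]
By weight, it suffices to treat the components of $\tr(u\phi_V^{v+2})$. If $r$ divides $n$, then $V_n=V^{\otimes n}$ and $u_n$ descend to $\bM\times Y$, and Proposition~\ref{prop:dirac} applies to them.

The supertrace of $\kappa_{V_n}u_n$ on $\pi_*(G'\otimes V_n)$ is additive in the complex of $\cU$-modules $G'$, since the operator is induced by a natural transformation at the chain level. By Lemmas~\ref{lem:spinor} and~\ref{lem:trace}, we obtain
\begin{equation}\label{eq:poly}
\sum_ic_i\int_{Z_i}\td(Z_i)\ch(P_i)\,\tr_{U_i\otimes V_n}\big(\kappa_{V_n}u_n\,e^{\phi_{U_i}}e^{\phi_{V_n}}\big)=0 .
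\end{equation}

Consider the contribution of the weight $j$ part of $e^{\phi_{V_n}}$. It vanishes for $j>v$, by the bound on $\ch(P_i)$. We examine its dependence on $n$, using \eqref{eq:cyc}.

The term $\kappa_0$ of $\kappa_{V_n}$ gives a multiple of $n^j$. The term $\langle a_0,\phi_{V_n}\rangle$ is a sum over the $n$ factors, and gives a polynomial in $n$ of degree at most $j+1$. The same holds for the diagonal part of the double sum $\langle\phi_{V_n},\phi_{V_n}\rangle$. The off-diagonal part gives the weight $j$ part of
\[
2\sum_{\substack{n_1+n_2+n_3=n\\ n_1\ge0,\ n_2,n_3\ge1}}\tr\big(u\,e^{n_1\phi}e_\alpha e^{n_2\phi}e^\alpha e^{n_3\phi}\big).
\]
For $a+b+c=j$, the sum of $n_1^an_2^bn_3^c/(a!\,b!\,c!)$ over this range is a polynomial in $n$ with leading term $n^{j+2}/(j+2)!$. By \eqref{eq:laptr}, the off-diagonal part is therefore a polynomial of the form
\[
\frac{n^{j+2}}{(j+2)!}\,\Delta\tr(u\phi^{j+2})+O(n^{j+1}).
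\]

Thus the left side of \eqref{eq:poly} is a polynomial in $n$. It vanishes for infinitely many $n$, so it is zero. By Lemma~\ref{lem:spinor}, its coefficient of $n^{v+2}$ is
\[
\pm\frac{2^m\lambda}{(v+2)!}\vint\Delta\tr(u\phi^{v+2}).\qedhere
\]
\end{proof}

\section{Virasoro constraints}\label{sec:vir}

\subsection{Moduli spaces}

\begin{dfn}\label{dfn:moduli}
A \emph{Calabi--Yau fourfold} is a smooth projective fourfold $X$ with a holomorphic volume form $\varpi$ and with $H^i(\cO_X)=0$ for $i=1,2,3$. A \emph{projective moduli space} on $X$ is a projective scheme $M$ which is open in the moduli space of simple perfect complexes without negative self-extensions. We require that the complexes have a fixed Chern character with non-zero Hilbert polynomial, and that some determinant of cohomology descends to an ample line bundle on $M$.
\end{dfn}

This covers Gieseker moduli spaces without strictly semistable sheaves \cite[Chapter 8]{HL}, Hilbert schemes of subschemes of codimension at least two, and moduli spaces of stable pairs. In each case the polarization given by the Grassmannian or GIT construction is a determinant of cohomology. We treat one connected component at a time.

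Let us put $M$ in the setting of Convention~\ref{conv}. The derived stack of perfect complexes on $X$ has tangent complex $\cA[1]$, where $\cA=R\Gamma(X,\End\FF)$ and $\FF$ is the universal complex. The identification is given by the Atiyah class. The stack is $(-2)$-shifted symplectic, with pairing $\langle a,b\rangle=\int_X\varpi\tr(ab)$ \cite{PTVV}. The tangent map of the determinant is the trace \cite{STV}.

Suppose first that the rank $r$ is non-zero. Let $\fM$ be the open substack, with the same points as $M$, of the derived fiber of the determinant. It is a $\mu_{|r|}$-gerbe over a derived scheme $\bM$, whose truncation is $M$ because $H^1(\cO_X)=0$. The complex $\fg$ is the traceless part of $\cA$. We get an orthogonal decomposition
\begin{equation}\label{eq:split}
\cA=\fg\oplus(\cO\cdot1\oplus\cO\cdot z),\qquad\langle1,z\rangle=1,\quad\langle1,1\rangle=\langle z,z\rangle=0,
\end{equation}
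where $z$ is a generator of $H^4(\cO_X)$. In particular, the symplectic form restricts to a symplectic form on $\fM$, and this descends to $\bM$.

Determinants of cohomology are defined on $\fM$, so a power of the ample line bundle on $M$ extends to $\bM$. By Serre vanishing, the sections of a high power extend too, and embed $\bM$ in a projective space. The obstruction theory on $M$ is the one of \cite{OT}, since $\fg|_M=\tau_{[1,3]}(\cA|_M)$.

If the rank is zero, choose a line bundle $\mathcal L$ with $\chi(\mathcal L,F)\ne0$ for the complexes $F$ in $M$. The spherical twist along $\mathcal L$ is an autoequivalence \cite{ST}, and takes them to complexes of rank $-\chi(\mathcal L,F)$. It preserves $M$, the algebra $\cA$, the Atiyah class, and the Serre pairing up to a scalar. We define $\fM$, the pairing and \eqref{eq:split} using the twisted complexes, and let $\FF$ be the inverse twist of their universal family.

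In both cases, $\phi=\phi_\FF$ is the inclusion $\fg\to\cA$, regarded as a linear function on $\fg$. Since $\phi$ and $\psi=\psi_\FF$ commute, the descendents \eqref{eq:desc} lift to the tautological classes
\begin{equation}\label{eq:lift}
p_i(\gamma)=\int_X\tr(\phi^ie^\psi)\,\gamma\ \in\ H^{i+b-a}(\bM,\Lambda^i\LL),\qquad\gamma\in H^{a,b}(X).
\end{equation}
This means that \eqref{eq:desc} and \eqref{eq:lift} agree on every smooth projective $Z\to\fM$, and so they have the same virtual integrals.

\subsection{The Witt generators are gradients}
Define tautological classes
\[
\eta_j=\langle1,\phi^j\rangle\in H^{j-4}(\bM,\Lambda^j\LL),\qquad\zeta_j=\langle z,\phi^j\rangle\in H^j(\bM,\Lambda^j\LL),
\]
and vector fields $\xi_k=\frac1{k+2}\grad\eta_{k+2}$ for $k\ge-1$.

\begin{lem}\label{lem:grad}
One has
\begin{align}
\xi_k(\eta_j)&=j\,\big(\eta_{j+k}-\zeta_{k+1}\eta_{j-1}-\eta_{k+1}\zeta_{j-1}\big),\label{eq:xieta}\\
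\xi_k(p_i(\gamma))&\equiv i\,\big(p_{i+k}(\gamma)-\zeta_{k+1}p_{i-1}(\gamma)\big)\pmod{\eta_{k+1}\cT}.\label{eq:xip}
\end{align}
After pullback to any smooth projective $Z\to\fM$,
\begin{equation}\label{eq:div}
\dv\xi_k=T_k-2(k+1)\zeta_k .
\end{equation}
\end{lem}

\begin{proof}
By cyclicity, the derivative of $\eta_j$ in the direction $x\in\fg$ is $j\langle x,\phi^{j-1}\rangle$. So $\xi_k$ is the orthogonal projection of $\phi^{k+1}$ to $\fg$, namely
\[
\xi_k=\phi^{k+1}-\zeta_{k+1}\cdot1-\eta_{k+1}\cdot z .
\]
This gives \eqref{eq:xieta}. Likewise, the derivative of $\tr(\phi^ie^\psi)$ in the direction $x$ is $i\tr(x\phi^{i-1}e^\psi)$. This gives \eqref{eq:xip}, because the components of $\tr(z\phi^{i-1}e^\psi)$ are tautological.

Let $\Theta$ be the operator $x\mapsto\sum_{i+j=k}\phi^ix\phi^j$ on $\cA$. The divergence of $\xi_k$ is the trace of the $\fg$-block of $\Theta$. By \eqref{eq:split}, it equals
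\[
\tr_\cA\Theta-\langle z,\Theta(1)\rangle-\langle1,\Theta(z)\rangle=\tr_\cA\Theta-2(k+1)\zeta_k .
\]
Finally, apply Lemma~\ref{lem:trace} to the projection $X\times Z\to Z$, with $V=\FF\otimes\FF^\vee$ and $N=\Omega^k_Z[k]$. It gives
\[
\tr_\cA\Theta=\sum_{i+j=k}\int_X\td(X)\tr(\phi^ie^\psi)\tr(\phi^je^{-\psi})=T_k.\qedhere
\]
\end{proof}

\subsection{Integration by parts}
Fix an orientation of $M$. Theorem~\ref{thm:harm}, Lemma~\ref{lem:taut} and \eqref{eq:leib} show that for all $\omega\in\cT$,
\begin{equation}\label{eq:parts}
\vint\Big(\xi_k(\omega)+\tfrac12\dv(\xi_k)\,\omega\Big)=-\frac1{2(k+2)}\vint\eta_{k+2}\,\Delta\omega .
\end{equation}
This is the origin of the factor $\frac12$ in $L_k$. It remains to show that the right side vanishes. Let $\cN\subset\cT$ be the ideal of classes $h$ such that $\vint h\omega=0$ for all $\omega\in\cT$. A tautological class in $H^j(\bM,\Lambda^i\LL)$ with $j<0$ pulls back to zero on every smooth variety, and so lies in $\cN$.

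\begin{lem}\label{lem:null}
The ideal $\cN$ is stable under $\xi_1$, and contains every $\eta_j$.
\end{lem}

\begin{proof}
By the preceding observation, $\eta_j\in\cN$ for $j\le3$. So the right side of \eqref{eq:parts} vanishes for $k=1$. By \eqref{eq:leib}, the derivation $\xi_1$ preserves $\cT$. For $h\in\cN$ and $\omega\in\cT$, applying \eqref{eq:parts} to $h\omega$ gives
\[
\vint\xi_1(h)\,\omega=-\vint h\,\Big(\xi_1(\omega)+\tfrac12\dv(\xi_1)\,\omega\Big)=0 .
\]
Hence $\xi_1(h)\in\cN$. The second claim follows by induction on $j$ from \eqref{eq:xieta} with $k=1$.
\end{proof}

\begin{thm}\label{thm:vir}
Let $M$ be an oriented projective moduli space on a Calabi--Yau fourfold $X$. For all $f\in\DD^X$ and $k\ge-1$,
\begin{equation}\label{eq:vir}
\vint\big(L_kf-\zeta_{k+1}R_{-1}f-(k+1)\zeta_kf\big)=0 .
\end{equation}
Consequently $\vint L_{\mathrm{wt}_0}f=0$.
\end{thm}

\begin{proof}
Since $\Delta f\in\cT$, Lemma~\ref{lem:null} shows that the right side of \eqref{eq:parts} vanishes for $\omega=f$ and every $k$. By \eqref{eq:xip} and the same lemma, $\xi_k(f)\equiv R_kf-\zeta_{k+1}R_{-1}f$ modulo $\cN$. Together with \eqref{eq:div}, this gives \eqref{eq:vir}.

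Now apply \eqref{eq:vir} to $R_{-1}^{k+1}f$, multiply by $(-1)^k/(k+1)!$, and sum over $k\ge-1$. The sum is finite. The term $\zeta_iR_{-1}^{i+1}f$ occurs for $k=i-1$ with coefficient $(-1)^i/i!$, and for $k=i$ with the opposite coefficient. Only $L_{\mathrm{wt}_0}f$ remains.
\end{proof}

\section{Specializations}\label{sec:spec}

\subsection{Fixed determinant}
In non-zero rank the constraints take a form parallel to those of \cite{MOOP,vB}.

\begin{cor}\label{cor:det}
Suppose that the rank $r$ is non-zero, and realize descendents by the universal family with fixed determinant. Then for all $f\in\DD^X$ and $k\ge-1$,
\[
\vint\Big(L_kf-\tfrac1rR_{-1}\big(p_{k+1}(\pt)f\big)\Big)=0 .
\]
\end{cor}

\begin{proof}
The condition $\langle1,z\rangle=1$ says that $\varpi z=\pt/r$. So $\zeta_j=p_j(\pt)/r$, and the statement is \eqref{eq:vir}.
\end{proof}

\subsection{Transcendental insertions}

\begin{cor}
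Let $\gamma\in H^4(X,\CC)$ be orthogonal to $H^4(X,\QQ)\cap H^{2,2}(X)$, and let $\FF$ be the family of Section~\ref{sec:vir}. For all $j$ and all $f\in\DD^X$,
\[
\vint f\cdot\int_X\ch_j(\FF)\,\gamma=0 .
\]
\end{cor}

\begin{proof}
First let $\gamma'\in H^{4,0}\oplus H^{3,1}$. By \eqref{eq:lift}, the classes $p_0(\gamma')$ and $p_1(\gamma')$ lie in negative cohomology groups, and hence in $\cN$. Lemma~\ref{lem:null} and \eqref{eq:xip} with $k=1$ show by induction that $p_i(\gamma')\in\cN$ for all $i$.

By linearity, we may assume that $f$ is a product of classes $\int_X\ch_l(\FF)\beta$ with $\beta$ rational. The integral in the statement is then a rational linear function of $\gamma\in H^4(X)$. It vanishes on $H^{4,0}\oplus H^{3,1}$, and hence also on the conjugate subspace. It is therefore given by pairing with a rational class of type $(2,2)$.
\end{proof}

\section{Examples}\label{sec:ex}

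\subsection{The dimension constraint}
We have $\zeta_0=1$ and $\zeta_1=0$, and $T_0$ is the rank $\chi(F,F)$ of $\cA$. The derivation $R_0$ multiplies a class by its weight. For $k=0$, equation \eqref{eq:vir} therefore says that only descendents of weight $1-\frac12\chi(F,F)$ can have non-zero integrals. This number is the virtual dimension $v$.

\subsection{Hilbert schemes of points}
Let $M$ be the Hilbert scheme of $n$ points on $X$, with universal subscheme $\mathcal Z$ and tautological bundle $\cO^{[n]}$. Then $v=n$, $r=1$, and $\FF$ is the ideal sheaf of $\mathcal Z$. Since $\ch_i(\FF)=0$ for $i=1,2,3$, we have
\[
p_1(\pt)=p_2(\pt)=0,\qquad\tfrac12T_1=p_1(\td X)=-c_1(\cO^{[n]}).
\]
Corollary~\ref{cor:det} with $k=1$ reads
\[
\vint R_1f=\vint c_1(\cO^{[n]})\,f .
\]
For $\gamma\in H^2(X)$, put $\alpha=\int_X\ch_4(\cO_{\mathcal Z})\gamma$ and $\beta=\int_X\ch_5(\cO_{\mathcal Z})\gamma$. Then $R_1\alpha=2\beta$, and for $n\ge2$ we get
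\[
2(n-1)\vint\beta\,\alpha^{n-2}=\vint c_1(\cO^{[n]})\,\alpha^{n-1}.
\]

For $n=2$ this can be checked by hand. The map $\mathcal Z\to M$ is a double cover of smooth varieties, and $c_1(\cO^{[2]})$ pulls back to minus the ramification divisor. As $K_X$ is trivial, that divisor is also the first Chern class of the normal bundle of $\mathcal Z$ in $M\times X$. The Grothendieck--Riemann--Roch theorem for this embedding gives $2\beta=c_1(\cO^{[2]})\,\alpha$, in agreement with the constraint.

\end{document}
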